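# Mirror symmetry for colored HOMFLYPT homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend the colored HOMFLYPT homology of Webster and Williamson, in deformed form, to a finitely generated link invariant for arbitrary Young diagrams. We prove that, for every link, transposing all the diagrams exchanges two of the three gradings. We deduce the Gukov–Stošić mirror symmetry between Λᵏ-colored and Symᵏ-colored homology for every knot. We also prove that the Gorsky–Hogancamp sheaves on the isospectral Hilbert scheme are coherent.

## 1. Introduction

Webster and Williamson [WW] proved that the triply graded homology proposed in [MSV] is a link invariant categorifying the HOMFLYPT polynomial colored by one-column diagrams. Later constructions treat rows (Hogancamp [Ho]) and arbitrary diagrams (Cautis [Ca]; see also the projectors of Elias–Hogancamp [EH]). Hogancamp, Rose and Wedrich [HRW] deformed the column theory, and Conners [C2] compared it with the theory defined by column projectors.

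The colored polynomial is symmetric under transposing the colors and inverting $q$. Gukov and Stošić [GS] conjectured that this *mirror symmetry* lifts to homology; see also [GGS] and [C1, §1.2]. To my knowledge, the best previous results are:

* the uncolored case, due to Oblomkov–Rozansky [OR] and Gorsky–Hogancamp–Mellit [GHM];
* one row against one column for positive torus knots, and for positive torus links whose other components are uncolored, due to Conners [C1], by computing both sides.

We treat all links and all colors.

We work over $\mathbb C$ and write tridegrees as monomials in $A,Q,T$. The symbol $\doteq$ means equality up to a signed monomial. The Euler characteristic is the specialization $\epsilon$ given by $Q^{1/2}=q$, $T^{1/2}=-q^{-1}$.

Let $\lambda=(\lambda_1,\dots,\lambda_r)$ be a tuple of Young diagrams, with $k_i=|\lambda_i|$ and $k=\sum k_i$. Let $I_\lambda$ be the corresponding torus-fixed point of $\mathbb H=\prod_i\operatorname{Hilb}^{k_i}(\mathbb C^2)$, and $U_\lambda$ its standard affine neighborhood. For a finitely generated graded $\mathcal O(U_\lambda)$-module $M$, put

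$$
\mathcal P_\lambda(M)=\frac{\sum_i(-1)^i\operatorname{gdim}\operatorname{Tor}_i^{\mathcal O(U_\lambda)}(M,\mathbb C_{I_\lambda})}{\prod_{\text{boxes}}(1-Q^{l+1}T^{-a})(1-Q^{-l}T^{a+1})},
$$

where $a,l$ are arm and leg lengths. If all colors are rows, or all are columns, this is the Hilbert series of $M$.

**Theorem A.** For an oriented link $L$ colored by $\lambda$, the triply graded $\mathcal O(U_\lambda)$-module $\mathcal H_\lambda(L)$ defined in §3 has the following properties.

1. It is an invariant of the colored link, up to an overall shift.
2. It is finitely generated, and it categorifies the colored HOMFLYPT polynomial $P_\lambda(L)$:
$$\epsilon\,\mathcal P_\lambda(\mathcal H_\lambda(L))\doteq\frac{\prod_i f^{\lambda_i}}{(1-q^2)^{k}}\,P_\lambda(L).$$
Here $f^{\lambda_i}$ is the number of standard tableaux of shape $\lambda_i$.
3. **(Mirror symmetry.)** There is an isomorphism $\mathcal H_\lambda(L)\cong\mathcal H_{\lambda^t}(L)$ that fixes $A$ and exchanges $Q$ and $T$. It covers the isomorphism $U_\lambda\cong U_{\lambda^t}$ induced by $(x,y)\mapsto(y,-x)$. In particular, it exchanges the two series $\mathcal P$.
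4. If all colors are columns, its graded dimension is, up to shift, $\prod_i[k_i]!$ times that of the deformed Webster–Williamson homology of [HRW]. If all colors are rows, setting the deformation parameters to zero in its defining complex gives Hogancamp's homology.

For knots we obtain a statement about the original, undeformed theories. The Webster–Williamson complex $\mathsf W_k(K)$ of a $k$-colored knot is a module over the ring $\Lambda=\mathbb C[x_1,\dots,x_k]^{S_k}$ attached to a base point. Put

$$\overline W_k(K)=H\big(\mathsf W_k(K)\otimes^{L}_\Lambda\mathbb C\big).$$

This is reduction at the base point (compare [We, C3]), retaining the exterior algebra of the unknot $O$.

**Theorem B (the Gukov–Stošić symmetry).** For every knot $K$ and every $k\ge1$,

$$
\frac{\operatorname{gdim}HHH_{\mathrm{Sym}^k}(K)}{\operatorname{gdim}HHH_{\mathrm{Sym}^k}(O)}(A,Q,T)\ \doteq\ \frac{\operatorname{gdim}\overline W_k(K)}{\operatorname{gdim}\overline W_k(O)}(A,T,Q),
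$$

where $HHH_{\mathrm{Sym}^k}$ is Hogancamp's homology. Both sides are Laurent polynomials with nonnegative coefficients.

Gorsky and Hogancamp [GH, §1.4] attach to every braid a quasicoherent sheaf on the isospectral Hilbert scheme. They expect it to be coherent.

**Theorem C.** That sheaf is coherent for every braid.

For shapes other than rows and columns, $\mathcal H_\lambda$ is defined by localization. I do not claim that it agrees with the theories obtained from the projectors of [Ca] or [EH].

The idea that colors correspond to charts of a Hilbert scheme is due to Gorsky, Neguţ and Rasmussen [GNR]. The main new steps here are that insertion of full twists is equivariant for the $SL_2$-action of [GHM] (§4), and that the Garsia–Haiman determinants are eigenmaps in the sense of [EH] (§5).

## 2. Conventions and quoted results

We take $\deg x_i=Q$, $\deg y_i=T$, and $\operatorname{gdim}HH(\mathbb C[x])=(1+A)/(1-Q)$. Differentials have degree $(QT)^{1/2}$. The monomial $A^aQ^iT^j$ has homological degree $2j$ and *weight* $i-j$.

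Let $R=\mathbb C[x_1,\dots,x_N]$ and $B_s=Q^{-1/2}R\otimes_{R^s}R$. The Rouquier complexes of the two crossings are $[B_s\to T^{1/2}R]$ and $[T^{-1/2}R\to B_s]$. We write $\bar\beta$ for the Rouquier complex of a braid $\beta$, write tensor products by juxtaposition, and put $HHH=H\circ HH$.

Each edge of a braid diagram carries a variable acting on $\bar\beta$. Each passage $p$ of a strand through a crossing carries a homotopy $\xi_p$, equal to plus or minus the backward map between $B_s$ and $R$. The $\xi_p$ anticommute, square to zero, and commute with the edge variables. If $x_{p^-},x_{p^+}$ are the variables before and after $p$, then

$$
[d,\xi_p]=x_{p^-}-x_{p^+},\qquad \sum_p h(x_{p^-},x_{p^+})\,\xi_p=0 \tag{1}
$$

for every symmetric polynomial $h$ in two variables. The second identity holds crossing by crossing: the two homotopies have opposite signs, and left and right variables agree on $R$.

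For a component $c$ of the closure, put $\Xi_c=\sum_{p\in c}\xi_p$. The $y$-ified complex of [GH] is

$$
CY(\beta)=T^{-(N-\#\text{components})/2}\,HH(\bar\beta)\otimes\mathbb C[y_c],\qquad D=d+\sum_c y_c\Xi_c .
$$

Its homology is $HY(\beta)$. We use the following results.

**(F1) Formal properties** [GH]. The functors $CY$ and $HY$ are defined on a monoidal triangulated category of $y$-ified complexes. An object $X$ consists of a complex $\bar X$ of Soergel bimodules, a permutation $w$, and a deformation of the differential on $\bar X[y]$ with square $\sum y_i(x^{\rm left}_{w(i)}-x_i^{\rm right})$. Braids give invertible objects satisfying the braid relations. We have

$$HY(XY)\cong HY(YX),\qquad HY\big((X\sqcup1)\sigma_N^{\pm1}(Y\sqcup1)\big)\cong HY(XY),$$

the second up to shift. Both isomorphisms are induced termwise by functorial maps of Hochschild groups, so they are natural in $X$ and $Y$.

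**(F2) Full twists** [GH, Theorem 1.5, Corollary 1.6]. Let $FT_k$ be the full twist, and let $J_k\subset\mathbb C[x_1,y_1,\dots,x_k,y_k]$ be the ideal generated by the alternating polynomials. Then

$$\bigoplus_{m\ge0}\operatorname{Hom}(\mathbf 1,FT_k^m)\cong\bigoplus_{m\ge0}J_k^m$$

as graded $\mathbb C[x,y]$-algebras. Reduction modulo $y$ identifies $\operatorname{Hom}(\mathbf 1,\overline{FT}{}_k^{\,m})$ with $J_k^m/(y)J_k^m$. Here Hom means homotopy classes of all degrees.

**(F3) Hard Lefschetz** [GHM, Theorems 1.6–1.11, Corollary 1.12]. Choose a base point on each component $c$, with variable $x_c$, and order the passages starting there. Put

$$
e=\sum_c\Big(x_c\frac{\partial}{\partial y_c}+\frac12\sum_{p<p'\text{ on }c}\xi_p\xi_{p'}\Big). \tag{2}
$$

Then $HY(\beta)$ is a rational representation of $SL_2$, with raising operator $e$ and with the weight grading above.

To match conventions, note that (1) gives $[d,\sum_c\sum_{p<p'}\xi_p\xi_{p'}]=2\sum_c x_c\Xi_c$, so $[D,e]=0$. The quadratic sum is the operator $u_2$ of [GHM] for the closed braid, and $2e$ is their $F_2$. The choices involved do not affect homology. Moving a base point past $p$ changes $e$ by $\pm[D,\xi_p\partial_{y_c}]$, and terms $\Xi_c\Xi_{c'}$ act by zero because $\Xi_c=[\partial_{y_c},D]$. Our shift makes the weight invariant under Markov moves and gives weight zero to the unit of an unlink.

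**(F4) Cells and eigenmaps** [EH, §§1, 7.6]. Label the two-sided cells of $S_k$ so that the longest element of the Young subgroup $S_{\lambda^t}$ lies in cell $\lambda$. The cell order is then the dominance order $\le$. This gives tensor ideals $\mathsf S_{\le\lambda}$ and $\mathsf S_{<\lambda}$ in the Soergel category $\mathsf S$.

Let $p_\lambda$ be the central idempotents of the Hecke algebra $\mathbf H$ over $\mathbb Q(q)$. The classes of objects of $\mathsf S_{\le\lambda}$ span $\bigoplus_{\rho\le\lambda}\mathbf Hp_\rho$. The full twist acts on $\mathbf Hp_\lambda$ by $q^{2\kappa(\lambda)}$, where $\kappa(\lambda)=\sum_{(i,j)\in\lambda}(i-j)$, with $i$ the row and $j$ the column. The function $\kappa$ is strictly monotone for dominance.

Elias and Hogancamp prove that for each $\lambda$ there is a homogeneous map $a:\mathbf 1\to\overline{FT}_k$ such that $B\otimes a$ is invertible in $K^b(\mathsf S/\mathsf S_{<\lambda})$ for all $B$ in cell $\lambda$. They put the twist on the left; the reflection anti-involution moves it to the right.

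**(F5) Hilbert schemes** [Ha1]. Index rows and columns from zero, and put

$$\Delta_\lambda=\det\big(x_s^iy_s^j\big)_{1\le s\le k,\ (i,j)\in\lambda}.$$

Thus $\epsilon(\deg\Delta_\lambda)=q^{2\kappa(\lambda)}$. The isospectral Hilbert scheme is $\mathbb X=\operatorname{Proj}\bigoplus J_k^m$, and $\pi:\mathbb X\to\operatorname{Hilb}^k(\mathbb C^2)$ is finite.

The chart $U_\lambda=\{\Delta_\lambda\neq0\}$ is smooth and affine. Its ring is generated by the ratios $f/\Delta_\lambda$ with $f$ alternating, and its only torus-fixed point is $I_\lambda$.

The fiber $\pi^{-1}(I_\nu)$ has one point, and its ring is the Garsia–Haiman module. The quotient of that ring by $(y)$ is $\operatorname{Ind}_{S_\nu}^{S_k}\mathbb C$ as an $S_k$-module.

## 3. Construction and invariance

Present $L$ as the closure of a braid $b$. Let $\beta$ be its blackboard cable, with $k_i$ parallel copies of the $i$-th component. Mark one right endpoint of $b$ on each component. This gives $r$ blocks of marked positions in $\beta$. Each of the $k$ components of the closure of $\beta$ passes through exactly one marked position, which we take as its base point.

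Let $\Theta$ be the product of the full twists on the blocks. Put

$$S=\mathbb C[x_c,y_c: c\text{ marked}],\qquad J=\prod_iJ_{k_i}\subset S,\qquad \mathcal R=\bigoplus_mJ^m,\qquad \Delta_\lambda=\prod_i\Delta_{\lambda_i}.$$

By (F2), we can choose cycles $a(f):\mathbf 1\to\Theta$ representing $f\in J$, linearly and homogeneously in $f$. Inserting $a(f)$ on the right gives $S$-linear chain maps

$$\mu_f:CY(\beta\Theta^m)\to CY(\beta\Theta^{m+1}).$$

These make $M(\beta)=\bigoplus_{m\ge0}HY(\beta\Theta^m)$ a graded $\mathcal R$-module.

**Definition.** Put

$$\mathcal C_\lambda(L)=\operatorname{colim}\Big(CY(\beta)\xrightarrow{\mu_{\Delta_\lambda}}CY(\beta\Theta)\xrightarrow{\mu_{\Delta_\lambda}}\cdots\Big),$$

with the $m$-th term shifted by $(\deg\Delta_\lambda)^{-m}$. Its homology is

$$\mathcal H_\lambda(L)=M(\beta)[\Delta_\lambda^{-1}]_0,$$

where the subscript refers to $m$. This is the module of sections over $U_\lambda$ of the sheaf on $\mathbb H$ defined by $M(\beta)$.

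**Lemma 1 (sliding).** Let $\Phi,\Phi'$ be full twists on blocks of $n$ adjacent strands. Let $\gamma$ be a braid with $\gamma\Phi=\Phi'\gamma$, whose permutation $w$ carries the first block to the second. Under any fixed equivalence $\gamma\Phi\simeq\Phi'\gamma$,

$$\gamma\otimes f\simeq c\cdot w(f)\otimes\gamma\qquad(f\in J_n),$$

with $c\in\mathbb C^\times$ independent of $f$. Moreover, $\Phi\otimes f\simeq f\otimes\Phi$ as maps $\Phi\to\Phi^2$.

*Proof.* Conjugation by $\gamma$ gives a degree-preserving isomorphism $\operatorname{Hom}(\mathbf 1,\Phi)\to\operatorname{Hom}(\mathbf 1,\Phi')$. It is $w$-semilinear over $\mathbb C[x,y]$, since the variables slide along strands up to homotopy. By (F2), both sides are ideals, and $w$ identifies them.

Every endomorphism of a nonzero ideal of a polynomial ring is multiplication by a polynomial. So our isomorphism is $cw$ for a nonzero scalar $c$.

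For the last assertion, take $\gamma=\Phi=\Phi'$ and the identity equivalence. Precomposing with $f\ne0$ gives $f^2=cf^2$, so $c=1$. ∎

**Proof of Theorem A(1).** By cofinality, $\mathcal H_\lambda$ is also the colimit over $\mathbb N^r$ of $HY(\beta\prod_i FT_{k_i}^{m_i})$. Each isomorphism below intertwines insertion of $f\in J_{k_i}$ up to a nonzero scalar independent of $f$. After rescaling the terms, it therefore induces an isomorphism of colimits that is linear over all the ratios $f/\Delta_{\lambda_i}$.

Braid relations in $b$ do not involve the twists. To change a marked endpoint, slide its twists through $\beta$ using Lemma 1, and carry them around the closure using (F1). Repeating this reaches every endpoint on that component. To pass from $b_1b_2$ to $b_2b_1$, slide all twists through the cable of $b_2$ and use (F1).

For stabilization, we may assume that the last strand of $b$ is marked. Let its block have size $n$. The positive cabled crossing of $n$ strands with $l$ strands satisfies

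$$c_{n,l}=(c_{n,l-1}\sqcup1)\,\sigma_{n+l-1}\cdots\sigma_l .$$

Destabilizing its last strand gives

$$c_{n,l-1}\,\sigma_{n+l-2}\cdots\sigma_l=\sigma_{n-1}\cdots\sigma_1\,c_{n,l-1}.$$

So $n$ destabilizations turn $c_{n,n}$ into $(\sigma_{n-1}\cdots\sigma_1)^n=FT_n$. The negative crossing similarly becomes $FT_n^{-1}$. By naturality in (F1), stabilization just replaces one index $m_i$ by $m_i\pm1$, up to shift. This changes the colimit only by a shift. ∎

## 4. Mirror symmetry

Let $G=SL_2$ act on $S$ by the standard representation on each pair $(x_c,y_c)$, so that $e$ acts as $\sum x_c\partial_{y_c}$. The ideal $J$ is $G$-stable. The element $w\in G$ with $wx_c=y_c$ and $wy_c=-x_c$ satisfies

$$w\Delta_\lambda=\pm\Delta_{\lambda^t}.$$

**Lemma 2 (Leibniz rule).** For $f\in J$, the maps $[e,\mu_f]$ and $\mu_{ef}$ are homotopic through an $S$-linear homotopy.

*Proof.* The complex of maps $\mathbf 1\to\Theta$ on the marked strands is the Hochschild degree zero part of $CY(\Theta)$. So (2) acts on it, and hence on its homology $J$. The difference between this action and $\sum x_c\partial_{y_c}$ is an $S$-linear endomorphism of $J$ of degree $Q/T$. No nonzero polynomial has that degree, so the two actions agree. Therefore $e\,a(f)-a(ef)$ is a boundary.

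For any element $a$ of this complex, closed or not, let $\mu_a$ be insertion of $a$. It is $S$-linear, and

$$[D,\mu_a]=\mu_{Da},\qquad[\partial_{y_c},\mu_a]=\mu_{\partial_{y_c}a}.$$

In the diagram $(\beta\Theta^m)\Theta$, write $\Xi_c=\Xi_c'+\Xi_c''$, where $\Xi_c''$ collects the passages in the last factor. By our choice of base points, these are the last passages on $c$. Formula (2) therefore gives

$$[e,\mu_a]=\mu_{ea}+\tfrac12\sum_c\Xi_c'\,\mu_{\Xi_c''a}.$$

Now take $a=a(f)$, which is even and closed. Differentiating $Da=0$ gives $\Xi''_ca=-D\,\partial_{y_c}a$.

The commutator $[D,\Xi'_c]$ is the difference between the right and left actions of $x_c$ on the last factor $\Theta$. It vanishes after composition with any insertion map, because an insertion is a bimodule map out of $\mathbf 1$. Hence

$$[e,\mu_a]=\mu_{ea}+\Big[D,\ \tfrac12\sum_c\Xi'_c\,\mu_{\partial_{y_c}a}\Big].$$

Together with the first paragraph, this proves the lemma. ∎

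Theorem B needs the symmetry at chain level, although (F3) gives a $G$-action only on homology. We obtain it from an explicit form of derived induction from the Borel subgroup.

**Proposition 3.** On homology, $g\mu_f=\mu_{gf}\,g$ for all $g\in G$ and $f\in J$. Moreover, there are a differential graded $S$-module $\mathcal I$ and quasi-isomorphisms

$$\mathcal C_\lambda(L)\longleftarrow \mathcal I\longrightarrow\mathcal C_{\lambda^t}(L).$$

The left map is $S$-linear and preserves degrees. The right map is $w$-semilinear, fixes $A$, and exchanges $Q$ and $T$.

*Proof.* Put $C_m=CY(\beta\Theta^m)$, and view $V_m=\mathbb C[G]\otimes C_m$ as the space of regular functions $G\to C_m$. Let $G$ act on $\mathbb C[G]$ by left translation. Put $\mathbf e=e\otimes1+1\otimes e$, and let $V_m^j$ be the subcomplex of total weight $j$. Define

$$\mathcal I_m=V_m^0\oplus V_m^2,\qquad D(\phi,\psi)=(D\phi,\ \mathbf e\phi-D\psi),\qquad \operatorname{ev}_g(\phi,\psi)=\phi(g).$$

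By (F3), $\mathbb C[G]\otimes H(C_m)$ is a rational $G$-module. In such a module, $\mathbf e$ maps weight $0$ onto weight $2$, and its kernel in weight $0$ is the space of invariants. Here the invariants are the functions $g\mapsto gv$ with $v\in H(C_m)$. So each $\operatorname{ev}_g:\mathcal I_m\to C_m$ is a quasi-isomorphism, and $\operatorname{ev}_g\operatorname{ev}_1^{-1}$ acts on homology as $g$.

Let $s\in S$ act on $V_m$ through multiplication by the invariant function $g\mapsto gs$. This commutes with $D$ and $\mathbf e$. Thus $\mathcal I_m$ is an $S$-module and $\operatorname{ev}_g$ is $g$-semilinear.

For homogeneous $f\in J$, define $\tilde\mu:V_m\to V_{m+1}$ by $(\tilde\mu\phi)(g)=\mu_{gf}\phi(g)$. The function $g\mapsto gf$ is an invariant of $\mathbb C[G]\otimes J$. Hence $\tilde\mu$ has total weight zero, and Lemma 2 gives

$$[\mathbf e,\tilde\mu]=D\eta+\eta D$$

for a $\mathbb C[G]\otimes S$-linear map $\eta$ of total weight two. Then

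$$(\phi,\psi)\longmapsto(\tilde\mu\phi,\ \tilde\mu\psi+\eta\phi)$$

is an $S$-linear chain map $\mathcal I_m\to\mathcal I_{m+1}$. The map $\operatorname{ev}_g$ intertwines it strictly with $\mu_{gf}$. This proves the first assertion.

Take $f=\Delta_\lambda$ and $\mathcal I=\operatorname{colim}\mathcal I_m$. The maps $\operatorname{ev}_1$ and $\operatorname{ev}_w$ give the required quasi-isomorphisms. The sign in $w\Delta_\lambda$ is absorbed by rescaling terms.

Finally, grade $\mathcal I_m$ by the $A$-degree, the sum of the $Q$- and $T$-degrees (with the cone shift on $V_m^2$), and the weight of *right* translation on $\mathbb C[G]$. The maps $\tilde\mu$ and $\eta$ can be taken homogeneous, with right weight equal to the weight of $f$. If $\phi\in V_m^0$ has right weight $j$, then for $t$ in the diagonal torus,

$$\phi(tg)=t\phi(g),\qquad\phi(gt)=t^j\phi(g).$$

So $\phi(1)$ has weight $j$ and $\phi(w)$ has weight $-j$. Negating the weight while fixing the other two gradings is exactly the exchange of $Q$ and $T$. ∎

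**Proof of Theorem A(3).** By Proposition 3, $w$ acts on $M(\beta)$ semilinearly over $\mathcal R$ and exchanges $Q$ and $T$. Localize at $\Delta_\lambda$. ∎

Write $\operatorname{Kos}(x;C)$ for the Koszul complex of the marked variables $x_c$ acting on $C$. Koszul complexes preserve $S$-linear quasi-isomorphisms, and each $C_m$ is free over $\mathbb C[y]$. So Proposition 3 also gives:

**Corollary 4.** The homologies of $\operatorname{Kos}(x;\mathcal C_\lambda(L))$ and $\mathcal C_{\lambda^t}(L)/(y)$ are isomorphic after exchanging $Q$ and $T$.

## 5. The determinants are eigenmaps

Let $\mathsf S$ now be the Soergel category of $\prod_iS_{k_i}$. Its cells are tuples of partitions, ordered componentwise. Put

$$E_\lambda=\operatorname{Cone}(\Delta_\lambda:\mathbf 1\to\bar\Theta)\in K^b(\mathsf S),$$

with the appropriate shift on the source.

**Proposition 5.** If $Z\in K^b(\mathsf S_{\le\lambda})$, then $ZE_\lambda$ is homotopy equivalent to a complex in $\mathsf S_{<\lambda}$.

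*Proof.* The map $\Delta_\lambda$ is a composite of maps on the separate blocks. Its cone is an iterated extension of their cones, tensored with twists. It therefore suffices to treat one block.

Let $W=S_{\lambda^t}$ and $B=R\otimes_{R^W}R$. This is an indecomposable bimodule in cell $\lambda$. Work in $\mathsf D=K^b(\mathsf S/\mathsf S_{<\lambda})$. The graded ring $\mathcal E=\operatorname{End}_{\mathsf D}(B)$ is a nonzero quotient of $R\otimes_{R^W}R$. In particular, it is commutative and connected.

*Step 1: $B$ determines a fixed point.* Use (F2) to lift the map of (F4) to a homogeneous element $a\in J$. The commutative ring $\mathcal R$ acts on the sequence of objects $B\bar\Theta^m$. By (F4) and Lemma 1, $a$ acts invertibly. We obtain a graded homomorphism

$$\varphi:\mathcal R[a^{-1}]_0\to\mathcal E,\qquad\varphi(y_i)=0.$$

Its composite with the augmentation $\mathcal E\to\mathbb C$ is a torus-fixed point $p\in\mathbb X$. Write $\pi(p)=I_\nu$.

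The homogeneous function $\Delta_\nu/a$ is nonzero at $p$, so $\varphi(\Delta_\nu/a)$ is a nonzero scalar. Thus $B\otimes\Delta_\nu$ is invertible in $\mathsf D$. Taking Grothendieck classes gives

$$\kappa(\nu)=\kappa(\lambda).\tag{3}$$

*Step 2: a nonzero endomorphism.* Let $\delta\in R$ be the product of the positive roots of $W$. We claim that $\varphi(\delta)\ne0$. After tensoring on the right with $B$, this endomorphism becomes multiplication by $\delta$ in the middle of

$$BB=R\otimes_{R^W}R\otimes_{R^W}R.$$

Precompose with the map inserting $1$ in the middle. Postcompose with the longest Demazure operator of $W$ in the middle. The result is $|W|\operatorname{id}_B$, which is nonzero in $\mathsf D$. This proves the claim.

*Step 3: $\nu=\lambda$.* Suppose that $\nu\not\le\lambda$. By Young's rule, $\operatorname{Ind}_{S_\nu}^{S_k}\mathbb C$ then contains no nonzero $W$-alternating vector. By (F5) and Nakayama's lemma over $\mathcal O_{\mathbb H,I_\nu}$, the $W$-alternating summand of $\mathcal O_{\mathbb X,p}/(y)$ is zero.

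Since $\delta$ is alternating, there is $g\in\mathcal R[a^{-1}]_0$ with $g(p)\neq0$ and $g\delta\in(y)$. So $\varphi(g)\varphi(\delta)=0$. As $\varphi(g)$ has nonzero constant term, the lowest-degree part of this equation gives $\varphi(\delta)=0$. This contradicts Step 2.

Hence $\nu\le\lambda$, and (3) forces $\nu=\lambda$. Thus $BE_\lambda=0$ in $\mathsf D$.

*Step 4: the whole cell.* The complexes $Z$ with $ZE_\lambda=0$ in $\mathsf D$ form a thick left tensor ideal. Since $\Delta_\lambda$ is alternating, Lemma 1 gives $\bar\sigma_sE_\lambda\simeq E_\lambda\bar\sigma_s$. The ideal is therefore closed under right multiplication by $\bar\sigma_s$. It is then closed under right multiplication by $B_s$, which is a cone of shifts of $\mathbf 1$ and $\bar\sigma_s$.

So the ideal is two-sided. It contains $B$, hence all of $K^b(\mathsf S_{\le\lambda})$. Finally, a minimal complex stays minimal in $\mathsf S/\mathsf S_{<\lambda}$. If it becomes contractible there, all its terms lie in $\mathsf S_{<\lambda}$. ∎

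List the cells $\rho\le\lambda$ as $\rho_1,\dots,\rho_n$, with larger cells first. Repeated use of Proposition 5 gives

$$ZE_{\rho_1}\cdots E_{\rho_n}\simeq0\qquad\text{for }Z\in K^b(\mathsf S_{\le\lambda}).\tag{4}$$

## 6. Finite generation and the Euler characteristic

For $Z\in K^b(\mathsf S)$, placed on the marked strands, define the $\mathcal R$-module

$$\bar M(Z)=\bigoplus_{m\ge0}HHH(\bar\beta Z\bar\Theta^m).$$

The triangle defining $E_\rho$ and the last assertion of Lemma 1 give an exact sequence of $\mathcal R$-modules

$$\bar M(Z)\xrightarrow{\ \Delta_\rho\ }\bar M(Z)_{m\ge1}\longrightarrow\bar M(ZE_\rho).\tag{5}$$

**Proposition 6.** Let $\beta$ be any braid, with disjoint marked blocks that together meet every component of its closure. Then $M(\beta)$ and all the modules $\bar M(Z)$ are finitely generated over $\mathcal R$.

*Proof.* The summand $\bar M(Z)_0=HHH(\bar\beta Z)$ is finitely generated over $R$. Each unmarked variable acts on it as a marked one does, by sliding along its component until it first meets a marked position. So this summand is finitely generated over $S$.

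Suppose that $\bar M(ZE_\rho)$ is finitely generated. Since $\mathcal R$ is Noetherian, (5) and the previous paragraph show that $\bar M(Z)/\Delta_\rho\bar M(Z)$ is finitely generated. By induction on $m$, lifts of its homogeneous generators generate $\bar M(Z)$. Descending induction along (4), for the largest cell, proves the assertion for every $Z$.

Now number the component variables $y_1,y_2,\dots$, and put

$$M^{(j)}=\bigoplus_mH\big(CY(\beta\Theta^m)/(y_1,\dots,y_j)\big).$$

The first of these modules is $M^{(0)}=M(\beta)$, and the last is a shift of $\bar M(\mathbf 1)$. There are long exact sequences of $\mathcal R$-modules

$$\cdots\to M^{(j-1)}\xrightarrow{\ y_j\ }M^{(j-1)}\to M^{(j)}\to\cdots.\tag{6}$$

So $M^{(j-1)}/y_jM^{(j-1)}$ embeds in $M^{(j)}$. For each $m$, homological degrees are bounded below. Graded Nakayama and descending induction on $j$ finish the proof. ∎

Take one block consisting of all strands. The Hochschild degree zero part of $M(\beta)$ is then the module defining the sheaf of [GH, §1.4]. This proves **Theorem C**.

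**Proof of Theorem A(2).** Finite generation follows from Proposition 6 and the finiteness of $\pi$. Define

$$\chi_\nu(Z)=\epsilon\,\mathcal P_\nu\big(\bar M(Z)[\Delta_\nu^{-1}]_0\big).$$

The specialization is defined, because each factor in the denominator becomes $1-q^{\pm2h}$ for a hook length $h$. The function $\chi_\nu$ is additive on exact triangles, since connecting maps have degree $(QT)^{1/2}$, which specializes to $-1$. It therefore extends to a $\mathbb Q(q)$-linear function on the Hecke algebra $\mathbf H$ of $\prod_iS_{k_i}$. Extend $\kappa$ additively to tuples. We establish three properties.

(i) *$\chi_\nu(Z\bar\Theta)=q^{2\kappa(\nu)}\chi_\nu(Z)$.* Replacing $Z$ by $Z\bar\Theta$ shifts the localized module by $\deg\Delta_\nu$.

(ii) *If $\nu\not\le\lambda$, then $\chi_\nu$ vanishes on $\mathsf S_{\le\lambda}$.* For $\rho\le\lambda$, the function $\Delta_\rho/\Delta_\nu$ vanishes at $I_\nu$. By (5) and Nakayama's lemma, if $\bar M(ZE_\rho)$ has zero stalk at $I_\nu$, then so does $\bar M(Z)$. Now apply (4).

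(iii) *$\sum_\nu\chi_\nu(z)=\operatorname{Tr}(\beta z)$ for $z\in\mathbf H$.* Here $\operatorname{Tr}$ is the Jones–Ocneanu trace, normalized as the Euler characteristic of $HHH$ [Kh]. For $m\gg0$, Serre's theorems identify $\bar M(Z)_m$ with the sections of the $m$-th twist of its coherent sheaf on $\mathbb H$, and the higher cohomology vanishes. The torus localization formula (as in [Ha2, §3]) then gives

$$\operatorname{gdim}\bar M(Z)_m=\sum_\nu(\deg\Delta_\nu)^m\,\mathcal P_\nu\big(\bar M(Z)[\Delta_\nu^{-1}]_0\big).$$

Applying $\epsilon$ proves (iii) for $z=[Z\bar\Theta^m]$. Choose one $m$ that works for the finitely many indecomposables $Z$. The resulting classes form a basis of $\mathbf H$, because $\Theta$ is invertible. This proves (iii).

By (i), (ii) and (F4), $\chi_\nu$ vanishes on $\mathbf Hp_\lambda$ unless both $\kappa(\nu)=\kappa(\lambda)$ and $\nu\le\lambda$. These conditions force $\nu=\lambda$. So (iii) gives

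$$\chi_\lambda(1)=\chi_\lambda(p_\lambda)=\operatorname{Tr}(\beta p_\lambda).$$

The idempotent $p_\lambda$ is a sum of $\prod_if^{\lambda_i}$ primitive idempotents. By the cabling formula [LZ], inserting any one of them gives $P_\lambda(L)$, up to a common framing monomial. Finally, (6) shows that

$$\chi_\lambda(1)\doteq(1-q^{-2})^k\,\epsilon\,\mathcal P_\lambda(\mathcal H_\lambda(L)).\qquad∎$$

## 7. Rows and columns

### Rows

For a row, $\Delta_{(k)}$ is the Vandermonde determinant in $y$. It has homological degree $k(k-1)$, the top degree of $\overline{FT}_k$, where that complex has the single term $T^{\binom k2}R$. Modulo $y$, it is therefore a scalar multiple of the inclusion of this term. The scalar is nonzero by (F2): the part of $J_k$ of $x$-degree zero is $\Delta_{(k)}\mathbb C[y]$, so $\Delta_{(k)}\notin(y)J_k$.

Hogancamp's projector is the homotopy colimit of the powers of $\overline{FT}_k$ along these inclusions [Ho]. Its $y$-ified version appears in [BGHW, §5]. Hence

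$$H\big(\mathcal C_{(k)}(K)/(y)\big)\cong HHH_{\mathrm{Sym}^k}(K)\tag{7}$$

up to shift, and likewise for links colored by rows.

### Columns

On a block of $k$ strands, put $\mathcal B=R\otimes_\Lambda R$. A *column projector* is a bounded-below $y$-ified complex $P$, with trivial permutation and a closed degree-zero map $\iota:\mathbf 1\to P$, such that:

* the terms of $\bar P$ are finite sums of shifts of $\mathcal B$;
* $\operatorname{Cone}(\bar\iota)\,\mathcal B\simeq0$.

The deformed unital Abel–Hogancamp projector [AH, C1] is an example.

**Lemma 7.** Let $P$ be a column projector and $X$ a bounded-below $y$-ified complex. With colimits taken along $\Delta_{(1^k)}$, the maps

$$\operatorname{colim}_mCY(X\,FT_k^m)\longrightarrow\operatorname{colim}_mCY(XP\,FT_k^m)\longleftarrow CY(XP)$$

are $S$-linear quasi-isomorphisms.

*Proof.* The $y$-adic filtration is finite in each homological degree. So vanishing of homology below a given degree can be checked modulo $y$.

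Proposition 5 gives $\mathcal BE_{(1^k)}\simeq0$. By Lemma 1, every transition map in the middle system is therefore a quasi-isomorphism. This handles the right map.

The minimal complex of the positive half twist lies in degrees $\ge0$, and its degree-zero term is a shift of $\mathcal B$ [EW, Theorem 6.9]. Sums of shifts of $\mathcal B$ form a tensor ideal. So $\overline{FT}{}_k^{\,m}$, a product of $2m$ half twists, has a model whose terms in degrees $<2m$ lie in that ideal. These terms are killed by $\operatorname{Cone}(\bar\iota)$.

Thus the cone of the left map at stage $m$ has no homology below degree $2m-c$, with $c$ independent of $m$. The transition maps have homological degree zero, so the colimit of these cones is acyclic. ∎

Applying Lemma 7 one block at a time identifies $\mathcal H_\lambda(L)$, for column colors, with Conners's deformed infinite projector-colored homology. By [C2, Theorem 1.1], the graded dimension of the latter is $\prod_i[k_i]!$ times that of the homology of [HRW]. Together with (7), this proves **Theorem A(4)**.

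For Theorem B we need a comparison that retains the action of $x$. The following argument adapts constructions from [AH], [HRW] and [C2].

**Proposition 8.** For a knot $K$ there is, up to shift, a zigzag of $\mathbb C[x_1,\dots,x_k]$-linear quasi-isomorphisms

$$\mathcal C_{(1^k)}(K)\simeq\mathsf W_k(K)\otimes_\Lambda\mathbb C[x_1,\dots,x_k]\otimes\mathbb C[v_1,\dots,v_k],\qquad\deg v_j=TQ^{1-j}.$$

*Proof.* *Step 1: an explicit projector.* Write $z_i$ and $x_i$ for the left and right variables of $\mathcal B$. Put

$$g_i=\sum_{j=1}^kv_j\,h_{j-1}(z_i,x_i),$$

where $h_n$ is the complete symmetric polynomial. With odd variables $\theta_i$ of degree $(T/Q)^{1/2}$, define

$$P=Q^{-\binom k2}\mathcal B[\theta,v,y],\qquad D_P=\sum_i\Big((z_i-x_i)\theta_i+(y_i-g_i)\frac{\partial}{\partial\theta_i}\Big).$$

Since $\sum_iz_i^j=\sum_ix_i^j$ in $\mathcal B$, we have $D_P^2=\sum_i(z_i-x_i)y_i$.

Up to signs and shift, $\bar P$ is the $\mathcal B$-dual of the Tate free resolution of $R$ over $\mathcal B$; see [GHM, §1.1]. The algebra $\mathcal B$ is Frobenius over $\mathbb C[z]$, so $\mathcal B$-duality agrees with $\mathbb C[z]$-duality up to shift. Let $\iota$ be the inclusion $R\cong\operatorname{Hom}_{\mathcal B}(R,\mathcal B)\subset\mathcal B$. It is closed, because its image is killed by $z_i-x_i$ and by $\partial/\partial\theta_i$.

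The augmented resolution splits over $\mathbb C[z]$. So its dual $\operatorname{Cone}(\bar\iota)$ is contractible as a complex of left modules. Then $\operatorname{Cone}(\bar\iota)\mathcal B=\operatorname{Cone}(\bar\iota)\otimes_\Lambda R$ is contractible as a complex of bimodules. Thus $P$ is a column projector, and Lemma 7 gives $\mathcal C_{(1^k)}(K)\simeq CY(\beta P)$.

*Step 2: eliminating $y$ and $\theta$.* Let $V=HH(\bar\beta\mathcal B)$. Up to shift, $CY(\beta P)$ is $V[\theta,v,y]$ with differential $d+\sum_iy_i\Xi_i+D_P$.

Filter by powers of the ideal generated by the $\theta_i$ and the $y_i-g_i$. This filtration is finite in each homological degree. Its positive graded pieces are acyclic, because of the Koszul differential $\sum(y_i-g_i)\partial/\partial\theta_i$. So the quotient map onto

$$\Big(V[v],\ d+\sum_ig_i\Xi_i\Big)$$

is a quasi-isomorphism.

*Step 3: removing the twist.* The $i$-th component of the cable is a path with edge variables $t_0=x_i,t_1,\dots,t_n=z_i$ and homotopies $\xi_1,\dots,\xi_n$. Consider the Koszul complex on independent symbols $t_a,\xi_a$, with $d\xi_a=t_{a-1}-t_a$. The element

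$$h_{j-1}(t_0,t_n)\sum_a\xi_a-\sum_ah_{j-1}(t_{a-1},t_a)\,\xi_a$$

is a cycle, since its differential telescopes. The sequence $t_{a-1}-t_a$ is regular, so this cycle is the boundary of a homogeneous element quadratic in the $\xi_a$.

Let these quadratic elements act on $V$, and call their sum over all components $u_j$. By (1),

$$[d,u_j]=\sum_ih_{j-1}(x_i,z_i)\,\Xi_i.$$

The operator $u=\sum_jv_ju_j$ preserves degrees and is nilpotent, because $V$ is bounded. It commutes with the edge variables and the $\Xi_i$. Hence

$$\exp(-u)\,d\,\exp(u)=d+\sum_ig_i\Xi_i .$$

So the complex of Step 2 is $\mathbb C[x]$-linearly isomorphic to $(V[v],d)$.

*Step 4: merging the cable.* Factor $\mathcal B$ as the split bimodule ${}_RR_\Lambda$ followed by the merge bimodule ${}_\Lambda R_R$. We use the fork-sliding equivalences for the Rickard complexes defining $\mathsf W_k$: a split slides through any crossing up to homotopy equivalence [HRW, C2].

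Slide the split once around the knot, using the trace property of Hochschild homology at each closure arc. This replaces the whole cable by a single $k$-colored strand. The split then meets the merge from the other side, and their composite is the free $\Lambda$-module $\mathbb C[x_1,\dots,x_k]$. Thus, up to shift,

$$V\simeq\mathsf W_k(K)\otimes_\Lambda\mathbb C[x_1,\dots,x_k].$$

The variables $x_i$ act by endomorphisms of the merge bimodule, which was not moved. So the equivalence is $\mathbb C[x]$-linear. ∎

**Proof of Theorem B.** The Koszul complex of $x_1,\dots,x_k$ on $\mathbb C[x]$ is a finite free resolution of $\mathbb C$ over $\Lambda$. Proposition 8 therefore gives, up to shift,

$$H\big(\operatorname{Kos}(x;\mathcal C_{(1^k)}(K))\big)\cong\overline W_k(K)\otimes\mathbb C[v_1,\dots,v_k].$$

The space $\overline W_k(K)$ is a shift of $H(\operatorname{Kos}(x;V))$. It is finite-dimensional, because $H(V)$ is finitely generated over $\mathbb C[x]$ by the first paragraph of the proof of Proposition 6. Corollary 4 and (7) now give

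$$\operatorname{gdim}HHH_{\mathrm{Sym}^k}(K)(A,Q,T)\doteq\frac{\operatorname{gdim}\overline W_k(K)(A,T,Q)}{\prod_{j=1}^k(1-QT^{1-j})}.$$

Dividing by the same identity for the unknot gives the stated equality.

It remains to prove positivity. The Hochschild groups in $\mathsf W_k(K)$ are computed by the Koszul complex on the differences between left and right power sums of each colored strand. For each $j\le k$, the sum of the $j$-th differences over all strands acts by zero on every singular Soergel bimodule. A constant change of Koszul generators therefore splits off an exterior algebra on $k$ generators, naturally and $\Lambda$-linearly. Up to shift, that algebra is $\overline W_k(O)$. So the right-hand ratio is the graded dimension of a finite-dimensional vector space. ∎

## References

[AH] M. Abel, M. Hogancamp, *Categorified Young symmetrizers and stable homology of torus links II*, arXiv:1510.05330.

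[BGHW] W. Ballinger, E. Gorsky, M. Hogancamp, J. Wang, *Stable deformed $\mathfrak{gl}_N$ homology of torus knots*, arXiv:2507.00175.

[Ca] S. Cautis, *Remarks on coloured triply graded link invariants*, Algebr. Geom. Topol. 17 (2017).

[C1] L. Conners, *Row-column mirror symmetry for colored torus knot homology*, arXiv:2303.16271.

[C2] L. Conners, *Fray functors and equivalence of colored HOMFLYPT homologies*, arXiv:2405.00875.

[C3] L. Conners, *Doubly-graded exponential growth of colored torus knot homology*, arXiv:2512.20597.

[EH] B. Elias, M. Hogancamp, *Categorical diagonalization of full twists*, arXiv:1801.00191.

[EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).

[GGS] E. Gorsky, S. Gukov, M. Stošić, *Quadruply-graded colored homology of knots*, arXiv:1304.3481.

[GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, arXiv:1712.03938.

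[GHM] E. Gorsky, M. Hogancamp, A. Mellit, *Tautological classes and symmetry in Khovanov–Rozansky homology*, arXiv:2103.01212.

[GNR] E. Gorsky, A. Neguţ, J. Rasmussen, *Flag Hilbert schemes, colored projectors and Khovanov–Rozansky homology*, arXiv:1608.07308.

[GS] S. Gukov, M. Stošić, *Homological algebra of knots and BPS states*, arXiv:1112.0030.

[Ha1] M. Haiman, *Hilbert schemes, polygraphs and the Macdonald positivity conjecture*, J. Amer. Math. Soc. 14 (2001).

[Ha2] M. Haiman, *Vanishing theorems and character formulas for the Hilbert scheme of points in the plane*, Invent. Math. 149 (2002).

[Ho] M. Hogancamp, *Categorified Young symmetrizers and stable homology of torus links*, arXiv:1505.08148.

[HRW] M. Hogancamp, D. Rose, P. Wedrich, *Link splitting deformation of colored Khovanov–Rozansky homology*, arXiv:2107.09590.

[Kh] M. Khovanov, *Triply-graded link homology and Hochschild homology of Soergel bimodules*, Internat. J. Math. 18 (2007).

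[LZ] X.-S. Lin, H. Zheng, *On the Hecke algebras and the colored HOMFLY polynomial*, Trans. Amer. Math. Soc. 362 (2010).

[MSV] M. Mackaay, M. Stošić, P. Vaz, *The 1,2-coloured HOMFLY-PT link homology*, Trans. Amer. Math. Soc. 363 (2011).

[OR] A. Oblomkov, L. Rozansky, *Dualizable link homology*, preprint (2019); *Soergel bimodules and matrix factorizations*, preprint (2020).

[We] P. Wedrich, *Exponential growth of colored HOMFLY-PT homology*, arXiv:1602.02769.

[WW] B. Webster, G. Williamson, *A geometric construction of colored HOMFLYPT homology*, arXiv:0905.0486.
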